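\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\numberwithin{equation}{section}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\GLt}{\widetilde{\GL}}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title[Poles of $L$-functions of metaplectic classical groups]{On metaplectic Eisenstein series of large rank and the poles of standard and tensor product $L$-functions}
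\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We locate the poles in $\Re(s)>\frac12$ of the twisted standard $L$-function of any genuine cuspidal representation, generic or not, of the $N$-fold cover of a split symplectic or orthogonal group. They are half-integers. Moreover a pole forces the Satake parameter at every unramified place to contain the summand predicted by Arthur's conjectures. We prove a similar theorem for twists by genuine cusp forms on $\GL(r)$ that have a cuspidal Shimura lift. The proof turns one pole into square-integrable residues of Eisenstein series on groups of arbitrarily large rank, and then uses the unitary dual.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $F$ be a number field containing the $2N$-th roots of unity, and let $\A$ be its ring of adeles. Let $G_n$ be one of the split groups $\Sp_{2n}$, $\SO_{2n+1}$ (with $n\geq1$) or $\SO_{2n}$ (with $n\geq2$), and let $\Gt_n(\A)$ be its $N$-fold metaplectic cover. Take genuine irreducible unitary cuspidal representations $\pi$ of $\Gt_n(\A)$ and $\tau$ of the corresponding cover $\GLt_r(\A)$. The dual group $\Gh_n$ of the cover is an orthogonal or symplectic group in $d=2n$ or $2n+1$ variables. For $v$ outside a finite set $S$, the Satake parameters of $\pi_v$ and $\tau_v$ are therefore multisets $Y_v$ and $X_v$ of $d$ and $r$ complex numbers. Put
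\[
L^S(s,\pi\times\tau)=\prod_{v\notin S}\ \prod_{x\in X_v,\ y\in Y_v}(1-xyq_v^{-s})^{-1}.
\]
For $r=1$ this is the twisted standard $L$-function of $\pi$.

Gao \cite{Gao} continued this function meromorphically by Langlands' method of constant terms. That method does not say where the real poles are. Arthur's conjectures, transported to covering groups, predict that a pole at $s_0>\frac12$ occurs only when $2s_0$ is an integer, and that it is caused by a summand $\tau\boxtimes\Sym^{b-1}(\C^2)$ of the parameter of $\pi$ with $b\in 2s_0-1+2\Z_{\geq0}$. We shall verify this prediction at the level of Satake parameters.

By a \emph{Shimura lift} of $\tau$ we mean a unitary cuspidal representation $\tau^\natural$ of the linear group $\GL_r(\A)$ with Satake parameters $X_v$ for $v\notin S$. One always exists when $r=1$. After translating $s$ by an imaginary number, we may and do assume that the central character of $\tau^\natural$ is trivial on $\R_{>0}$. Our main result (see Theorem \ref{T:main}) is the following.

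\begin{Thm*}
Assume that $r=1$, or more generally that $\tau$ has a Shimura lift. Suppose $L^S(s,\pi\times\tau)$ has a pole at $s_0$ with $\Re(s_0)>\frac12$.
\begin{enumerate}[(a)]
\item The lift $\tau^\natural$ is self-dual, and $2rs_0\in\Z$.
\item One has $2s_0\in\Z$ if $r$ is $1$ or a prime, or if there is one place $v\notin S$ such that $q_v^{-1/4}<|x|<q_v^{1/4}$ for all $x\in X_v$.
\item If $2s_0\in\Z$, then for every $v\notin S$ the multiset $Y_v$ contains
\[
\{xq_v^{\,j}\ :\ x\in X_v,\ \ j=1-s_0,\ 2-s_0,\dots,\ s_0-1\}.
\]
If in addition $r$ is odd, then $2s_0-1$ is odd when $\Gh_n$ is orthogonal and even when $\Gh_n$ is symplectic.
\end{enumerate}
\end{Thm*}

There is no hypothesis on $\pi$. For linear groups, results of this type were obtained for $r=1$ by Kudla and Rallis \cite{KR}, M{\oe}glin \cite{Mo}, and Ginzburg, Jiang and Soudry \cite{GJS}, using the doubling method and the theta correspondence. For all $r$ they follow from Arthur's classification \cite{Ar}, and for the double cover of $\Sp_{2n}$ from the work of Gan and Ichino \cite{GI}. For higher covers of $\Sp_{2n}$, Kaplan \cite{Ka} has constructed doubling integrals for these $L$-functions; see also \cite{Liu} for $n=1$. We use neither an integral representation of $L^S(s,\pi\times\tau)$ nor a trace formula.

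Our point of departure is Takeda's work \cite{T1,T2} on the twisted symmetric square $L$-function, which builds on that of Bump and Ginzburg \cite{BG}. He controls an Eisenstein series induced from an exceptional representation by computing constant terms and descending in rank. We use Eisenstein series of a similar kind, induced from $\pi$ and a string of $k$ copies of $\tau$; for $r=1$ the string is an exceptional representation in the sense of Kazhdan and Patterson \cite{KP}. But we let the rank go up. The central step (see Theorem \ref{T:tower}) reads as follows.

\begin{Thm*}
In the situation of the previous theorem there is $s_1\in s_0+\Z_{\geq0}$ with the following property. For infinitely many $k$, the group $\Gt_{n+kr}(\A)$ has a non-zero genuine square-integrable automorphic form whose Satake parameter at each $v\notin S$ is
\[
Y_v+\sum_{l=0}^{k-1}\big(X_vq_v^{s_1+l}+X_vq_v^{-s_1-l}\big).
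\]
\end{Thm*}

A unitary parameter can contain two long strings of this shape only if the gap between them is filled, and the first theorem follows.

Two of the ideas here are borrowed. The use of the unitary dual to exclude poles is due to Kim \cite{Kim}. Applied to a maximal parabolic subgroup alone, it cannot see poles that lie inside a complementary series. The comparison of Eisenstein series induced from $\chi|\det|^s\otimes\pi$ for general linear groups of different sizes appears, for linear groups, in \cite{Mo,GJS}. What we add is the passage to infinitely many ranks, which removes the complementary series, and a maximality argument that makes it unnecessary to know the poles of the local intertwining operators at the places in $S$.

The theorem falls short of the full analytic theory one would like. We do not prove a functional equation, and we say nothing about poles in $\Re(s)\leq0$. For $r\geq2$ we assume the existence of $\tau^\natural$, and in general we obtain only rationality of $s_0$. For the standard $L$-function the result is unconditional.

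Section 2 describes the covers and their $L$-functions. Section 3 contains the local argument. Section 4 collects what we need about intertwining operators, and Section 5 constructs the square-integrable forms. The main theorem is proved in Section 6.

\begin{center}{\bf Notations}\end{center}

We fix an injective character of $\mu_N$, and ``genuine'' refers to it. We write $N'=N/\gcd(N,2)$. The set $S$ contains the archimedean places, the places above $2N$, and the places where $\pi$, $\tau$ or a fixed additive character $\psi$ of $F\backslash\A$ is ramified. When $v\notin S$ is fixed, $q=q_v$ is the size of its residue field and $\varpi$ is a uniformizer.

The \emph{exponent} of $z\in\C^\times$ is $e(z)=\log_q|z|$. Unions of multisets are written additively, and $Xz$ and $X^{-1}$ are formed element by element. For $k\geq0$, the \emph{segment} of length $k$ and center $z$ is
\[
z[k]=\{zq^{(k-1)/2},\ zq^{(k-3)/2},\dots,\ zq^{-(k-1)/2}\},
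\]
and we put $X[k]=\sum_{x\in X}x[k]$.

\section{\bf The metaplectic covers of classical groups}

\subsection{\bf The covers}

Fix one of the three series $G_m$. The diagonal torus $T$ of $G_m$ has cocharacter lattice $\Lambda=\bigoplus_{i=1}^m\Z\epsilon_i$. We let $\Gt_m$ be the $N$-fold Brylinski--Deligne cover \cite{BD} attached to the quadratic form $\mathsf Q(y)=\sum y_i^2$. In the notation of \cite{GG} it is given by the bisector $D(y,y')=\sum y_iy_i'$ and $\eta=1$. For $\Sp_{2m}$ this is Matsumoto's cover. It splits over $G_m(F)$, over unipotent subgroups, and over $K_v=G_m(\mathcal O_v)$ for $v\notin S$.

We write $\GLt_r$ for the preimage of a $\GL_r$-block of a standard Levi subgroup. Different blocks are identified by conjugating with permutation matrices. In
\[
L_k=\underbrace{\GL_r\times\cdots\times\GL_r}_{k}\times G_n\subseteq G_{n+kr}
\]
the cocharacter lattices of the factors are orthogonal for $\mathsf Q$, so the preimages of the factors commute. Hence the ordinary tensor product $\tau\otimes\cdots\otimes\tau\otimes\pi$ is a genuine cuspidal representation of $\widetilde L_k(\A)$. The metaplectic tensor product required in \cite{T2} is not needed for these covers.

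\subsection{\bf Satake parameters}

Let $v\notin S$. The cover of $T(F_v)$ has cocycle $\prod_i(t_i,t_i')_N$, and its center is the preimage of $(F_v^{\times N'})^m$. Since $-1$ is an $N$-th power, we have $(\varpi,\varpi)_N=1$, and $y\mapsto(y(\varpi),1)$ is a Weyl-equivariant homomorphism on $N'\Lambda$.

An unramified genuine character $\chi$ of the center determines an unramified principal series. Put
\[
z_i=\gamma_v\,\chi(\epsilon_i(\varpi^{N'}),1),\qquad 1\leq i\leq m.
\]
Here $\gamma_v=1$ unless $N\equiv2\pmod 4$, in which case $\gamma_v=\pm1$ is the Weil factor of $\varpi$ with respect to $\psi_v$.

For a root $\alpha$, let $n_\alpha=N/\gcd(N,\mathsf Q(\alpha^\vee))$ and $\chi_\alpha=\chi(\alpha^\vee(\varpi^{n_\alpha}),1)$. The numbers $\chi_\alpha$ with $\alpha>0$ are the values at $(z_1,\dots,z_m)$ of the positive roots of
\[
\Gh_m=\begin{cases}
\SO_{2m+1}(\C)&\text{for $\Sp_{2m}$ with $N$ odd, and for $\SO_{2m+1}$ with $4\mid N$},\\
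\Sp_{2m}(\C)&\text{for $\Sp_{2m}$ with $N$ even, and for $\SO_{2m+1}$ with $4\nmid N$},\\
\SO_{2m}(\C)&\text{for $\SO_{2m}$}.
\end{cases}
\]
The \emph{parameter} of the spherical constituent is the multiset $\{z_1^{\pm1},\dots,z_m^{\pm1}\}$, with $1$ adjoined when $\Gh_m=\SO_{2m+1}(\C)$. For $\GLt_r$ the parameter is $\{z_1,\dots,z_r\}$, and twisting by $|\det|^{s/N'}$ multiplies it by $q^{-s}$.

The Gindikin--Karpelevich formula (\cite{McN}, \cite{Gao}) says that the intertwining operator for a Weyl element $w$ sends the normalized spherical vector to the normalized spherical vector times
\begin{equation}\label{E:GK}
\prod_{\alpha>0,\ w\alpha<0}\frac{1-q^{-1}\chi_\alpha}{1-\chi_\alpha}.
\end{equation}

\subsection{\bf The $L$-functions}

When $r=1$, compose the central character of $\tau$ with $a\mapsto(a^{N'},1)$, and divide by the Weil factor if $N\equiv2\pmod4$. The result is a Hecke character, and it is a Shimura lift of $\tau$.

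From now on $r$ is arbitrary, and we assume that $\tau^\natural$ exists and is normalized as in the introduction. Let $\rho=\Sym^2$ if $\Gh_n$ is symplectic and $\rho=\wedge^2$ if it is orthogonal. We abbreviate
\[
R(s)=L^S(s,\tau^\natural\times(\tau^\natural)^\vee),\qquad B(s)=L^S(s,\tau^\natural,\rho),\qquad \LL(s)=L^S(s,\pi\times\tau)B(2s).
\]
These functions are meromorphic, and their Euler products converge absolutely for $\Re(s)$ large.

\begin{Lem}\label{L:auxiliary}
The functions $R$ and $B$ are holomorphic and non-zero for $\Re(s)>1$, and $R$ has a simple pole at $s=1$. For $v\notin S$, every $x\in X_v$ satisfies $|e(x)|<\frac12$.
\end{Lem}

\begin{proof}
The assertions about $R$ and $X_v$ are in \cite{JS}, as is the absolute convergence of
\[
L^S(s,\tau^\natural\times\tau^\natural)=L^S(s,\tau^\natural,\Sym^2)\,L^S(s,\tau^\natural,\wedge^2)
\]
for $\Re(s)>1$. In that half-plane the first factor on the right is holomorphic by \cite{BG,T1,T2}, and the second by \cite{Kim}. Their product does not vanish there, so neither factor does.
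\end{proof}

\section{\bf Unramified unitary representations}

Throughout this section we fix $v\notin S$.

\subsection{\bf The shape of a unitary parameter}

\begin{Prop}\label{P:unitary}
The parameter of a genuine unitary spherical representation of $\GLt_m(F_v)$ is a sum of segments $z_i[k_i]$ with $|e(z_i)|<\frac12$. The parameter of such a representation of $\Gt_m(F_v)$ has the form
\begin{equation}\label{E:shape}
\sum_i\big(z_i[k_i]+z_i^{-1}[k_i]\big)+\sum_j\varepsilon_j[l_j],\qquad |e(z_i)|<1,\quad\varepsilon_j=\pm1,
\end{equation}
where all the $l_j$ are odd if $\Gh_m$ is orthogonal, and all are even if $\Gh_m$ is symplectic.
\end{Prop}

\begin{proof}
For split linear groups this is part of the classification of the unramified unitary dual; see \cite{Tad} for $\GL_m$ and \cite{MT} for the classical groups. (For $\SO_{2m}$ one first induces to $\operatorname{O}_{2m}$.) We reduce to that case.

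The genuine Iwahori--Hecke algebra of the cover has the same Bernstein presentation as the Iwahori--Hecke algebra of the split linear group with the same dual group (\cite{Sa}, \cite{McN}, \cite{GG}). The generators are the $T_w$, for $w$ in the finite Weyl group, and the $\theta_y$, for $y\in N'\Lambda$. The resulting isomorphism matches spherical modules with equal parameters. (If $\gamma_v=-1$, one also twists by the central element $-1$ of the dual group, which does not affect unitarity.)

This isomorphism respects the involutions. On both sides $T_w^*=T_{w^{-1}}$. For dominant $y$, the element $\theta_y$ is a positive multiple of the basis element $T_y$ supported on the double coset of $y(\varpi)$. Let $w_\ell$ be the longest Weyl element. The multiple is the same for $y$ and $-w_\ell y$. We have $T_y^*=T_{-y}$, and $T_{-y}T_{w_\ell}=T_{w_\ell}T_{-w_\ell y}$ because lengths add. Hence $\theta_y^*=T_{w_\ell}\theta_{-w_\ell y}T_{w_\ell}^{-1}$ on both sides.

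A unitary spherical representation of the cover thus gives a unitary module over the Hecke algebra of the linear group. By \cite{BM} (see also \cite{BC}), an irreducible Iwahori-spherical representation of a split linear group is unitary whenever its Hecke module is.
\end{proof}

\subsection{\bf Two lemmas on segments}

Let $X$ be a multiset of $r$ numbers with $X=X^{-1}$ and $|e(x)|<\frac12$ for all $x\in X$.

\begin{Lem}\label{L:GL}
If $u>1$, then $Xq^{u/2}+Xq^{-u/2}$ is not the parameter of a unitary representation of $\GLt_{2r}(F_v)$.
\end{Lem}

\begin{proof}
Let $\vartheta\in[0,\frac12)$ be the largest exponent in $X$. The largest exponent in the sum is $\vartheta+u/2>\frac12$. If the parameter were unitary, this exponent would be the top of a segment of length at least two, so the exponent $\vartheta+u/2-1$ would occur. But
\[
\vartheta-u/2<\vartheta+u/2-1<-\vartheta+u/2,
\]
so it occurs in neither summand.
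\end{proof}

The next lemma is the reason for letting the rank grow.

\begin{Lem}\label{L:gap}
Let $Y$ be a finite multiset and let $s>0$. Suppose that
\[
Y^{(k)}=Y+\sum_{l=0}^{k-1}\big(Xq^{s+l}+Xq^{-s-l}\big)
\]
has the form \eqref{E:shape} for infinitely many $k$, with the same parity of the $l_j$ prescribed each time.
\begin{enumerate}[(a)]
\item The image of $X$ in $\C^\times/q^{\Z}$ is stable, as a multiset, under multiplication by $q^{2s}$.
\item If $2s\in\Z$, then $Y$ contains $X[2s-1]$.
\item If $2s\in\Z$ and $r$ is odd, then $2s-1$ has the parity prescribed for the $l_j$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $p(z)$ be the multiplicity of $z$ in $\sum_{l\in\Z}Xq^{s+l}$, so that $p(zq)=p(z)$. Fix $z$. Choose an integer $j$ such that $e(zq^j)$ exceeds $|e(z)|+2$, $s+1$, and all the exponents in $Y$. For $k$ large, $zq^j$ has multiplicity $p(z)$ in $Y^{(k)}$, so it lies in $p(z)$ of the segments in \eqref{E:shape}.

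The center of each of these segments has exponent less than $1$. Its lowest exponent is therefore less than $2-e(zq^j)$, which is less than $e(z)$. So each of them contains $z$, and $z$ has multiplicity at least $p(z)$ in $Y^{(k)}$. Letting $k\to\infty$ and cancelling $\sum_{l\geq0}Xq^{s+l}$, we obtain
\begin{equation}\label{E:contain}
Y+\sum_{l\geq0}Xq^{-s-l}\ \supseteq\ \sum_{l\geq0}Xq^{s-1-l}.
\end{equation}

At very negative exponents $Y$ does not contribute. Hence the image of $Xq^{-s}$ in $\C^\times/q^\Z$ contains that of $Xq^s$. Both images have $r$ elements, which gives (a).

If $2s\in\Z$, the right side of \eqref{E:contain} is $X[2s-1]+\sum_{l\geq0}Xq^{-s-l}$. This gives (b).

For (c), fix a large real number $A$, and take $k$ much larger. Let $a$ be $A$ or $A-2$. Then $Y^{(k)}$ has exactly $r$ elements with exponent in $[a,a+1)$. A segment of \eqref{E:shape} contains exactly one such element if its top exponent is at least $a$, and none otherwise. Thus exactly $r$ segments have top exponent at least $A$, and no segment has top exponent in $[A-2,A)$. Call these $r$ segments long.

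The top exponents of $z_i[k_i]$ and $z_i^{-1}[k_i]$ differ by less than $2$, so either both are long or neither is. As $r$ is odd, some $\varepsilon_j[l_j]$ is long. Consequently $e(x)+s\equiv(l_j-1)/2\pmod\Z$ for some $x\in X$. Since $2s\in\Z$ and $|e(x)|<\frac12$, this forces $e(x)=0$ and $2s-1\equiv l_j\pmod2$.
\end{proof}

\section{\bf Induced representations and intertwining operators}

\subsection{\bf General facts}

Let $Q_k$ be the standard parabolic subgroup of $G_{n+kr}$ with Levi part $L_k$. Its reduced positive roots are, up to positive multiples,
\[
\alpha_{ab}^{\pm}=\epsilon_a\pm\epsilon_b\quad(1\leq a<b\leq k),\qquad \beta_a=\epsilon_a\quad(1\leq a\leq k).
\]
The relative Weyl group $W_k$ is the group of all signed permutations of $k$ letters, and its longest element is $w_0=-1$. (For $\SO_{2n}$ and $r$ odd, a sign change also acts on $G_n$ by an outer automorphism. This does not change $Y_v$.)

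Let $I_k$ be the space of $K$-finite vectors, spherical outside $S$, in the representation induced from $\tau^{\otimes k}\otimes\pi$. For $\lambda\in\C^k$ we twist the $a$-th copy of $\tau$ by $|\det|^{\lambda_a/N'}$. We write $E(f,\lambda)$ for the Eisenstein series of $f\in I_k$, and $M(w,\lambda)$ for the global intertwining operators.

We use the following facts from \cite[Chapters I, II and IV]{MW}, where finite central covers are treated throughout.
\begin{enumerate}[(E1)]
\item The series $E(f,\lambda)$ and the operators $M(w,\lambda)$ are meromorphic, and
\[
M(w_1w_2,\lambda)=M(w_1,w_2\lambda)M(w_2,\lambda).
\]
Thus $M(w,\lambda)$ is a product of operators induced from maximal parabolic subgroups of Levi subgroups, one for each root in $\Inv(w)=\{\alpha>0:w\alpha<0\}$. The factor for $\alpha^\pm_{ab}$ depends only on $\lambda_a\pm\lambda_b$. The factor for $\beta_a$ depends only on $\lambda_a$, and it is holomorphic for $\Re(\lambda_a)>C$, where $C$ is independent of $k$.
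\item For a maximal parabolic subgroup and unitary cuspidal data, any pole $u$ of the intertwining operator with $\Re(u)>0$ is simple. At such a pole the inducing representation twisted by $i\Im(u)$ is isomorphic to its Weyl conjugate, and the Eisenstein series has a non-zero residue which is square-integrable modulo the center.
\item The only non-zero cuspidal component of $E(f,\lambda)$ is its constant term along $Q_k$, namely $\sum_{w\in W_k}M(w,\lambda)f$. The poles of $E(f,\lambda)$, with their orders, are those of this constant term, and the same is true after taking residues. An automorphic form is square-integrable if its cuspidal exponents are strictly negative combinations of the simple roots.
\end{enumerate}

\subsection{\bf The long intertwining operator}

By \eqref{E:GK}, the operator $M(w_0,\lambda)$ on $I_k$ equals $c_k(\lambda)M_S(\lambda)$. Here $M_S(\lambda)$ is the tensor product of the local intertwining operators at the places in $S$, and $c_k$ is a scalar. We have
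\begin{equation}\label{E:c1}
c_1(s)=\frac{L^S(s,\pi\times\tau)\,B(2s)}{L^S(s+1,\pi\times\tau)\,B(2s+1)}
=\frac{\LL(s)}{\LL(s+1)}\cdot\frac{B(2s+2)}{B(2s+1)}.
\end{equation}
If $\tau^\natural$ is self-dual, then
\begin{equation}\label{E:ck}
c_k(\lambda)=\prod_{a=1}^kc_1(\lambda_a)\prod_{a<b}\frac{R(\lambda_a-\lambda_b)\,R(\lambda_a+\lambda_b)}{R(\lambda_a-\lambda_b+1)\,R(\lambda_a+\lambda_b+1)}.
\end{equation}
We need only one standard fact about the places in $S$.

\begin{Lem}\label{L:nonzero}
On a complex line not contained in its polar set, the operator $M_S(\lambda)$ has no zeros.
\end{Lem}

\begin{proof}
The local operators continue meromorphically as continuous operators on smooth vectors. (For the archimedean places, where the cover is trivial, see \cite[Chapter 10]{Wa}.) So if $M_S$ vanished at a point of the line on all $K$-finite vectors, it would vanish there on every holomorphic family of smooth sections.

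Let $U$ be the unipotent radical of $Q_k$. For $v\in S$, take the section $f_\lambda$ supported on the open cell with $f_\lambda(w_0^{-1}u)=h(u)\xi$. Here $\xi\neq0$ is a vector in the inducing representation, and $h\in C_c^\infty(U(F_v))$ has integral $1$. The intertwining integral of $f_\lambda$ takes the value $\xi$ at the identity for all $\lambda$. This is a contradiction.
\end{proof}

\begin{Prop}\label{P:real}
If $\LL$ has a pole at $s_0$ with $\Re(s_0)>0$, then $s_0$ is real and $\tau^\natural$ is self-dual. The largest pole of $\LL$ in $s_0+\Z_{\geq0}$ is simple.
\end{Prop}

\begin{proof}
Let $u$ be the pole in $s_0+\Z_{\geq0}$ with the largest real part. By \eqref{E:c1} and Lemma \ref{L:auxiliary}, we have $\ord_uc_1\leq\ord_u\LL<0$. By Lemma \ref{L:nonzero}, the operator $M(w_0,\cdot)$ for $k=1$ has a pole at $u$ of order at least $-\ord_u\LL$.

Now (E2) shows that $\ord_u\LL=-1$, and that $X_vq_v^{-i\Im(u)}$ is stable under inversion for all $v\notin S$. Taking determinants and using our normalization of the central character, we get $\Im(u)=0$. Strong multiplicity one then shows that $\tau^\natural$ is self-dual.
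\end{proof}

In the rest of this section and in the next, we assume that $\tau^\natural$ is self-dual.

\begin{Prop}\label{P:GLoperator}
The factor attached to a root $\alpha^{\pm}_{ab}$ in (E1), as a function of $u=\lambda_a\pm\lambda_b$, has at most a simple pole at $u=1$ and is holomorphic at every real $u>1$.
\end{Prop}

\begin{proof}
This factor is induced from an intertwining operator on $\GLt_{2r}(\A)$. Each of the two inducing representations is $\tau$ or a Weyl conjugate of it, and so has parameter $X_v=X_v^{-1}$. By (E2), a pole at $u>0$ is simple and yields a unitary representation with parameter $X_vq^{u/2}+X_vq^{-u/2}$. Lemma \ref{L:GL} excludes this for $u>1$.
\end{proof}

\section{\bf The Eisenstein series}

\subsection{\bf Singular strings}

For $s>0$ and $k\geq1$, consider the line
\[
\lambda(t)=(s+k-1+t,\ s+k-2+t,\ \dots,\ s+t)
\]
and the polynomial
\[
D_k(\lambda)=\prod_{a=1}^{k-1}(\lambda_a-\lambda_{a+1}-1).
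\]
At $\lambda(0)$ we have $\lambda_a-\lambda_b=b-a$ and $\lambda_a+\lambda_b\geq2s+1>1$ for $a<b$. By (E1) and Proposition \ref{P:GLoperator}, the only possible polar hyperplanes of $D_kM(w,\cdot)$ through $\lambda(0)$ are those on which some $\lambda_a$ is constant. By (E3) the same holds for $D_kE(f,\cdot)$.

These functions therefore restrict to meromorphic functions of $t$ near $0$. We denote the restrictions by $A(w,t)$ and $\mathcal E(f,t)$. We call the pair $(s,k)$ \emph{singular} if $A(w_0,t)f$ has a pole at $t=0$ for some $f\in I_k$. By (E1),
\begin{equation}\label{E:bounded}
(s,k)\ \text{is not singular if } s>C.
\end{equation}

\begin{Lem}\label{L:singular}
If $\LL$ has a pole at $s>0$, then $(s,k)$ is singular for all large $k$.
\end{Lem}

\begin{proof}
By Lemma \ref{L:auxiliary}, $D_k$ times the product over $a<b$ in \eqref{E:ck} is holomorphic and non-zero at $\lambda(0)$. On the line, the tensor product $L$-functions in $\prod_ac_1(\lambda_a)$ telescope. All the factors $B$ other than $B(2s+2t)$ have argument greater than $1$ at $t=0$. So, up to a function that is holomorphic and non-zero at $t=0$, the restriction of $D_kc_k$ is
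\[
\frac{\LL(s+t)}{L^S(s+k+t,\pi\times\tau)}.
\]
For large $k$ the denominator is an absolutely convergent Euler product, and the quotient has a pole at $t=0$.

Since $D_kM(w_0,\cdot)=(D_kc_k)M_S$, the line is not contained in the polar set of $M_S$. Lemma \ref{L:nonzero} finishes the proof.
\end{proof}

\subsection{\bf Square-integrability}

A pole of $\mathcal E(f,t)$ need not have a square-integrable leading coefficient. It does when the singular string cannot be shortened from below.

\begin{Prop}\label{P:L2}
Suppose that $(s,k)$ is singular, and that $(s+j,k-j)$ is not singular for $1\leq j<k$. Then $\Gt_{n+kr}(\A)$ has a non-zero genuine square-integrable automorphic form which, at every $v\notin S$, is a $K_v$-fixed Hecke eigenfunction with parameter
\[
Y_v+\sum_{l=0}^{k-1}\big(X_vq_v^{s+l}+X_vq_v^{-s-l}\big).
\]
\end{Prop}

\begin{proof}
We first show that $A(w,t)$ is holomorphic at $t=0$ for every $w\neq w_0$.

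If some $\alpha^-_{a,a+1}$ is not in $\Inv(w)$, then nothing cancels the zero of $D_k$ along $\lambda_a-\lambda_{a+1}=1$, and $A(w,t)=0$. So assume that $\Inv(w)$ contains every $\alpha^-_{a,a+1}$.

A root that is a positive combination of elements of $\Inv(w)$ lies in $\Inv(w)$. It follows that $\Inv(w)$ contains all the $\alpha^-_{ab}$. It also follows that the roots $\beta_a$ it contains are $\beta_1,\dots,\beta_i$ for some $i\geq0$, and that it contains $\alpha^+_{ab}$ for $a<b\leq i$. Since $w\neq w_0$, we have $i<k$.

Let $w_1$ be the permutation with
\[
w_1\lambda=(\lambda_k,\lambda_{k-1},\dots,\lambda_{i+1},\ \lambda_1,\lambda_2,\dots,\lambda_i),
\]
and let $w_2$ change the signs of the last $i$ coordinates. Then
\begin{align*}
\Inv(w_1)&=\{\alpha^-_{ab}:a<b,\ b>i\},\\
\Inv(w_2w_1)&=\Inv(w_1)\sqcup\{\alpha^\pm_{ab}:a<b\leq i\}\sqcup\{\beta_1,\dots,\beta_i\}\subseteq\Inv(w).
\end{align*}
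Hence $w=w_3w_2w_1$ with the lengths adding, and the roots of $\Inv(w)$ that correspond to $w_3$ are all of the form $\alpha^+_{ab}$. With $D_0=1$, write
\[
D_kM(w,\lambda)=M(w_3,w_2w_1\lambda)\circ\big(D_iM(w_2,w_1\lambda)\big)\circ\Big(\frac{D_k}{D_i}M(w_1,\lambda)\Big).
\]

The first and third factors are holomorphic at $\lambda(0)$ by Proposition \ref{P:GLoperator}. The third only permutes the copies of $\tau$, so it preserves $I_k$.

The middle factor is the identity if $i=0$. Otherwise it is induced from $D_iM(w_0,\cdot)$ on $\Gt_{n+ir}$, evaluated at $(\lambda_1,\dots,\lambda_i)$. On our line these coordinates describe the line attached to the pair $(s+k-i,i)$. That pair is not singular by hypothesis, so the middle factor is holomorphic at $t=0$. This proves the claim.

Now choose $f\in I_k$ such that $A(w_0,t)f$ has a pole at $0$, say of order $h\geq1$. By (E3) and the claim,
\[
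\phi=\lim_{t\to0}t^h\,\mathcal E(f,t)
\]
is a non-zero automorphic form whose only cuspidal component is $\lim_{t\to0}t^hA(w_0,t)f$. Its only cuspidal exponent is thus $-\lambda(0)/N'$. All the coordinates of this exponent are negative, so it is a strictly negative combination of the simple roots. Therefore $\phi$ is square-integrable.

For $v\notin S$, the function $\mathcal E(f,t)$ is a $K_v$-fixed Hecke eigenfunction whose eigenvalues are holomorphic in $t$. So $\phi$ is an eigenfunction with the eigenvalues at $t=0$, which are those of the stated parameter.
\end{proof}

\begin{Thm}\label{T:tower}
Suppose that $\LL$ has a pole at $s_0>0$. Then there is $s_1\in s_0+\Z_{\geq0}$ such that the conclusion of Proposition \ref{P:L2} holds, with $s=s_1$, for infinitely many $k$.
\end{Thm}

\begin{proof}
For each large $m$, the pair $(s_0,m)$ is singular by Lemma \ref{L:singular}. Let $j(m)$ be the largest $j<m$ such that $(s_0+j,m-j)$ is singular. Proposition \ref{P:L2} applies to the pair $(s_0+j(m),m-j(m))$. By \eqref{E:bounded} we have $j(m)\leq C$, so $j(m)$ takes some value $j$ for infinitely many $m$. Put $s_1=s_0+j$.
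\end{proof}

\section{\bf The standard and tensor product $L$-functions}

By Lemma \ref{L:auxiliary}, the functions $L^S(s,\pi\times\tau)$ and $\LL(s)$ have the same poles in $\Re(s)>\frac12$. The first theorem of the introduction is therefore contained in the following one. The second is Theorem \ref{T:tower} together with Proposition \ref{P:real}.

\begin{Thm}\label{T:main}
Let $\pi$ and $\tau$ be genuine irreducible unitary cuspidal representations of $\Gt_n(\A)$ and $\GLt_r(\A)$. Assume that $\tau$ has a Shimura lift, normalized as in the introduction. Suppose that
\[
\LL(s)=L^S(s,\pi\times\tau)\,L^S(2s,\tau^\natural,\rho)
\]
has a pole at $s_0$ with $\Re(s_0)>0$.
\begin{enumerate}[(a)]
\item The lift $\tau^\natural$ is self-dual, and $2rs_0\in\Z$.
\item One has $2s_0\in\Z$ if $r$ is $1$ or a prime, or if for some $v\notin S$ all the exponents of $X_v$ lie in $(-\frac14,\frac14)$.
\item If $2s_0\in\Z$, then $Y_v\supseteq X_v[2s_0-1]$ for every $v\notin S$. In particular $r(2s_0-1)\leq d$. If in addition $r$ is odd, then $2s_0-1$ is odd or even according as $\Gh_n$ is orthogonal or symplectic.
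\end{enumerate}
\end{Thm}

\begin{proof}
By Proposition \ref{P:real}, $s_0$ is real and $\tau^\natural$ is self-dual. Let $s_1$ be as in Theorem \ref{T:tower}, and let $v\notin S$.

The normalized diagonal matrix coefficient of a square-integrable $K_v$-fixed Hecke eigenfunction is the spherical function of its parameter. That function is therefore positive definite, and the parameter is unitary. By Proposition \ref{P:unitary}, we may apply Lemma \ref{L:gap} with $X=X_v$, $Y=Y_v$ and $s=s_1$.

Since $s_1-s_0\in\Z$, the image of $X_v$ in $\C^\times/q^\Z$ is stable under $q^{2s_0}$. The group generated by $q^{2s_0}$ in $\C^\times/q^\Z$ acts freely. Hence $2s_0$ has finite order $\delta$ in $\R/\Z$, and $\delta$ divides $r$. This proves (a).

Suppose that $\delta\geq2$. Then every $X_v$ contains $\delta$ numbers with the same argument whose exponents fill a coset of $\frac1\delta\Z/\Z$. These exponents lie in $(-\frac12,\frac12)$, so the largest and the smallest differ by $1-\frac1\delta\geq\frac12$. They cannot all lie in $(-\frac14,\frac14)$.

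If moreover $r$ is prime, then $\delta=r$, and all the elements of $X_v$ have the same argument. Their product has absolute value $1$, so $|\sum_{x\in X_v}x|\geq r\geq2$ for every $v\notin S$. For real $s>1$ this gives
\[
\log R(s)\geq4\sum_{v\notin S}q_v^{-s},
\]
which is impossible because the pole of $R$ at $1$ is simple. This proves (b).

Finally, suppose that $2s_0\in\Z$. Since $s_1-s_0$ is a non-negative integer, $X_v[2s_1-1]$ contains $X_v[2s_0-1]$, and $2s_1-1\equiv2s_0-1\pmod2$. So (c) follows from parts (b) and (c) of Lemma \ref{L:gap}.
\end{proof}

We end by spelling out the unconditional case $r=1$.

\begin{Cor}
Let $\pi$ be any genuine irreducible unitary cuspidal representation of $\Gt_n(\A)$. Let $\tau$ be a genuine irreducible unitary automorphic representation of $\GLt_1(\A)$, normalized as above.
\begin{enumerate}[(a)]
\item If $\Gh_n$ is orthogonal, then $L^S(s,\pi\times\tau)$ is holomorphic for $\Re(s)>0$, apart from possible poles at the integers $s_0\leq\frac{d+1}2$.
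\item If $\Gh_n$ is symplectic, then $L^S(s,\pi\times\tau)$ is holomorphic for $\Re(s)>\frac12$, apart from possible poles at $s_0=\frac32,\frac52,\dots,n+\frac12$.
\item A pole in these regions occurs only if $(\tau^\natural)^2=1$.
\item Suppose that $\pi_v$ is tempered for one $v\notin S$. Then the only possible pole in case (a) is a simple pole at $s=1$, and there is no pole in case (b).
\end{enumerate}
\end{Cor}

\begin{proof}
When $r=1$ and $\Gh_n$ is orthogonal, we have $B=1$. So (a), (b) and (c) follow from Theorem \ref{T:main}. If all the elements of $Y_v$ have absolute value $1$, then $Y_v$ contains no segment of length at least two, so $s_0\leq1$. A pole at $1$ is then simple by Proposition \ref{P:real}.
\end{proof}

\end{document}
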